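\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wn}[1]{|\!|\!|#1|\!|\!|}
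\newcommand{\by}{\mathbf y}
\newcommand{\bw}{\mathbf w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Finite-gap Schr\"odinger operators:\\ a Magic Formula and a Killip--Simon theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a spectral characterization of the half-line Schr\"odinger operators whose potentials are $L^2$-close to the isospectral torus of a finite-gap set $\E$. A potential has this property if and only if the essential spectrum lies in $\E$, the eigenvalues obey a Lieb--Thirring condition with exponent $3/2$, and the Weyl function obeys a quasi-Szeg\H o condition. This extends the theorem of Killip and Simon from the zero background to all finite-gap backgrounds, periodic or not. The proof rests on a Magic Formula: a rational discriminant built from an Ahlfors function of $\C\setminus\E$ sends each finite-gap operator to the sum of a Darboux transformation and its adjoint. Off the torus, the error in this formula is given by an exact sum rule.
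\end{abstract}

\section{Introduction and main results}

A Schr\"odinger operator on the half-line can be described by its potential or by its Weyl function, and few natural conditions on one side have an exact translation on the other. This paper provides such a translation for square-integrable perturbations of finite-gap potentials. We state it first and then describe the operator identity behind it.

\subsection{Finite-gap potentials and their perturbations}

Fix $g\ge1$ and $0=E_0<E_1<\dots<E_{2g}$, and let
\[
\E=[E_0,E_1]\cup[E_2,E_3]\cup\dots\cup[E_{2g},\infty).
\]
Throughout, potentials are real, belong to $L^2_\loc$, and are in the limit point case at infinity. We write $L_u$ for $-\partial_x^2+u$ on $\R$, and $H_u$ for the same expression on $[0,\infty)$ with a Dirichlet condition at $0$. The Weyl function of $H_u$ is $m(z)=w'(0)/w(0)$, where $w$ is an $L^2$ solution of $-w''+uw=zw$. Eigenvalues outside $\E$ are denoted by $\lambda_l$.

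The isospectral torus $\cT(\E)$ consists of the uniformly locally square-integrable potentials $q$ for which $L_q$ has spectrum $\E$ and is reflectionless on $\E$. These are the classical finite-gap potentials. There are a real-analytic function $Q$ on $\R^g/\Z^g$ and a vector $k\in\R^g$ such that $\cT(\E)$ is the set of all
\[
q_\theta(x)=Q(\theta+kx),\qquad\theta\in\R^g/\Z^g;
\]
see \cite[Chapter 1]{GH}. In general they are only quasi-periodic.

Deift and Killip \cite{DK} proved that $L^2$ potentials preserve the absolutely continuous spectrum of the free operator, and Killip \cite{K} did the same for periodic backgrounds. Killip and Simon found necessary and sufficient spectral conditions for a square-summable perturbation of the free Jacobi matrix \cite{KS03}, and later for $u\in L^2(0,\infty)$ \cite{KS09}. On the discrete side this theory has since been extended to periodic backgrounds with all gaps open by Damanik, Killip, and Simon \cite{DKS}, to every finite-gap set by Yuditskii \cite{Yud}, and recently to operator-valued coefficients \cite{Inf}. In the continuum, to our knowledge, no such characterization was known for any nonconstant background, not even for the one-gap Lam\'e potential. We obtain it for all finite-gap sets:

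\begin{theorem}[Killip--Simon theorem for finite-gap Schr\"odinger operators]\label{t:KS}
For a potential $u$ on $[0,\infty)$ the following are equivalent.
\begin{itemize}
\item[(a)] $\displaystyle\sum_{n\ge0}\ \inf_{q\in\cT(\E)}\|u-q\|^2_{L^2(n,n+2)}<\infty$.
\item[(b)] $u=Q\circ\theta+v$, where $v\in L^2(0,\infty)$ and $\theta:[0,\infty)\to\R^g$ is locally absolutely continuous with $\theta'-k\in L^2(0,\infty)$.
\item[(c)] $\sigma_\ess(H_u)\subset\E$, $\ \sum_l\dist(\lambda_l,\E)^{3/2}<\infty$, and
\begin{equation}\label{eq:QS}
\int_\E\log\biggl(\frac{|m(\lambda+i0)+i\sqrt\lambda|^2}{4\sqrt\lambda\,\Im m(\lambda+i0)}\biggr)\dist(\lambda,\R\setminus\E)^{1/2}\dd\lambda<\infty .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remarks}
(i) The integrand in \eqref{eq:QS} is nonnegative. For $\E=[0,\infty)$ this is the strong quasi-Szeg\H o condition of \cite{KS09}. Conditions (a) and (b) are the continuum counterparts of those in \cite{DKS} and \cite{Yud}.

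(ii) The phase has to be allowed to drift. The choice $\theta(x)=kx+((1+x)^{1/3},0,\dots,0)$ and $v=0$ satisfies (b), but the resulting potential is not an $L^2$ perturbation of any single $q\in\cT(\E)$.

(iii) No uniform bound on $u$ is assumed in (c). Sets with infinitely many gaps are not treated here.
\end{remarks}

Our starting point is the idea of Christiansen, Eichinger, and VandenBoom \cite{CEV}, which goes back to \cite{Yud}. The Ahlfors function of the resolvent domain is single-valued, so a finite-gap operator becomes periodic in coordinates attached to its zeros. It then satisfies a Magic Formula $\Delta(A)=S^p+S^{-p}$, with $\Delta$ rational and $S$ the shift. We use the same kind of discriminant.

\begin{definition}[Discriminant]
With the principal branch of the square root, let
\[
h(z)=\frac{\prod_{j=0}^g(z-E_{2j})}{\prod_{j=1}^g(z-E_{2j-1})},\qquad
\Psi=\frac{\sqrt{-h}-1}{\sqrt{-h}+1},\qquad \Delta=\Psi+\frac1\Psi .
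\]
\end{definition}

The function $\Psi$ is an Ahlfors function of $\C\setminus\E$. Its zeros are $c_0<0$ and one point $c_j$ in each gap $(E_{2j-1},E_{2j})$, and
\begin{equation}\label{eq:Delta}
\Delta(z)=2-\sum_{j=0}^g\frac{\alpha_j}{z-c_j},\qquad\alpha_j>0;
\end{equation}
see Appendix \ref{app:A}. We take real poles, as in \cite{Yud}. The complex poles of \cite{CEV} produce closed gaps, which would make the weight in \eqref{eq:sumrule} below vanish inside the bands.

A differential operator has no band matrix and no shift. The role of $S^p$ will be played by a Darboux transformation at the poles of $\Delta$. Write $[f_1,f_2]=f_1'f_2-f_1f_2'$, and suppose that no $c_j$ lies in $\sigma(L_u)$. Let $y_j$ and $w_j$ be real solutions at energy $c_j$, square-integrable near $-\infty$ and $+\infty$ respectively, with $[y_j,w_j]=\alpha_j$. Collect them into columns $y,w\in\R^{g+1}$ and set
\[
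K(x)=\int_{-\infty}^xy\,y^\intercal,\qquad
(\Theta f)(x)=f(x)-K(x)^{-1}y(x)\cdot\int_{-\infty}^xyf .
\]
The Gram matrix $K$ is positive definite, and $\Theta$ is the transformation of the double commutation method \cite{GT}. By \eqref{eq:Delta}, $\Delta(L_u)-2$ has the symmetric kernel $-w(x)\cdot y(x')$, $x'\le x$. Comparing kernels gives
\begin{equation}\label{eq:rho}
\tfrac12\|\Delta(L_u)-\Theta-\Theta^*\|_{HS}^2=\int_\R\rho\dd x,\qquad
\rho:=e\cdot K^{-1}e,\qquad e:=Kw-y .
\end{equation}
On the spectral side, let $m_\pm$ be the two half-line Weyl functions of $L_u$ and put
\begin{equation}\label{eq:ell}
\ell_u(\lambda)=\frac12\log\frac{|m_++m_-|^2}{4\Im m_+\Im m_-}(\lambda+i0)\in[0,\infty].
\end{equation}
The operator $L_u$ is reflectionless on $\E$ precisely when $\ell_u=0$ a.e.\ on $\E$.

\begin{theorem}[Magic Formula for Schr\"odinger operators]\label{t:magic}
Every $q\in\cT(\E)$ satisfies
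\[
\Delta(L_q)=\Theta+\Theta^* .
\]
More generally, let $u=q+v$ with $v\in L^2$ compactly supported, and suppose that no $c_j$ is an eigenvalue of $L_u$. Then
\begin{equation}\label{eq:sumrule}
\tfrac12\|\Delta(L_u)-\Theta-\Theta^*\|_{HS}^2
=\frac1\pi\int_\E\ell_u\,\Delta'\sqrt{4-\Delta^2}\dd\lambda+\sum_l\Phi_\Delta(\lambda_l),
\end{equation}
where $\Phi_\Delta=\frac12(\Psi^{-2}-\Psi^2)+2\log|\Psi|\ge0$.
\end{theorem}

\subsection{Consequences for spectral measures}

Let $\nu$ be the spectral measure of $H_u$, with density $\nu'=\pi^{-1}\Im m(\cdot+i0)$. The real part of $m$ matters in \eqref{eq:QS} only at high energies. If these are left untouched, the criterion involves $\nu$ alone:

\begin{corollary}\label{c:measure}
Suppose that, outside some compact set, $\nu$ agrees with the spectral measure of $H_q$ for some $q\in\cT(\E)$. Then $u$ satisfies \textup{(a)} and \textup{(b)} if and only if the support of $\nu$ outside $\E$ is a discrete set $\{\lambda_l\}$ with $\sum_l\dist(\lambda_l,\E)^{3/2}<\infty$ and
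\[
\int_{\E\cap[0,\Lambda]}|\log\nu'(\lambda)|\dist(\lambda,\R\setminus\E)^{1/2}\dd\lambda<\infty\qquad\text{for all }\Lambda>0 .
\]
\end{corollary}

In particular, nothing is required of the singular part of $\nu$ on a bounded part of $\E$.

\subsection{Methods and structure of the paper}

Section \ref{s:weyl} collects estimates for Weyl solutions. In Section \ref{s:magic} we prove the Magic Formula and show that its error controls the distance to the torus in a weak norm. That finite-gap potentials are fixed by suitable chains of Darboux transformations is classical \cite{VS}, as is the algebraic description of the torus that we use \cite{Mum}. What we add is the identity \eqref{eq:sumrule}, whose left side is the integral of a square, and the estimate of Proposition \ref{p:phase}.

The weight in \eqref{eq:sumrule} decays at infinity, so the Magic Formula alone cannot detect an $L^2$ norm. In Section \ref{s:step} we derive a second sum rule, with a weight growing like $\sqrt\lambda$. It yields the $L^2$ distance up to an error of indefinite sign, and this error involves only the weak norm. Here we follow the step-by-step method of \cite{KS03,KS09,Sim}, and the choice of weight is modelled on multi-cut equilibrium measures; cf.\ \cite{GNR}. The two sum rules are combined in Section \ref{s:proofs}. The appendices contain the facts we need about $\Psi$ and a version of Jensen's formula.

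\section{Weyl solutions}\label{s:weyl}

In this section we fix notation and estimate the Weyl solutions, first far below the spectrum and then at the points $c_j$.

\subsection{The isospectral torus}

Let $y(\cdot,z)$ and $w(\cdot,z)$ be the Weyl solutions of $L_u$ at $-\infty$ and $+\infty$. The functions $m_+=w'/w$ and $m_-=-y'/y$ are Herglotz in $z$. The diagonal Green's function $G=-1/(m_++m_-)$ satisfies
\begin{equation}\label{eq:Gprime}
G'=2Gy'/y-1 .
\end{equation}
Since $e^{2\ell_u}=|[y,w]|^2/|[y,\bar y][w,\bar w]|$, the function $\ell_u$ does not depend on the point $x$ at which $m_\pm$ are evaluated. If $L_u$ is bounded below, then for every $x$
\begin{equation}\label{eq:atk}
m_\pm(x,-\kappa^2)=-\kappa+o(\kappa^{-1/2}),\qquad\kappa\to\infty .
\end{equation}
Indeed, by \cite{GS}, $m_\pm+\kappa$ is up to an exponentially small error the Laplace transform of a function in $L^2(0,1)$. This holds in sectors off the real axis, and Phragm\'en--Lindel\"of carries \eqref{eq:atk} to the negative axis.

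Let $R(z)=\prod_{j=0}^{2g}(z-E_j)$, and let $r=\sqrt{-R}$ be analytic on $\C\setminus\E$ and positive on $(-\infty,0)$. A dot denotes $k\cdot\nabla_\theta$. We use the following classical facts \cite{GH,Mum}. For $q_\theta$ at $x=0$,
\begin{equation}\label{eq:torus}
G=\frac M{2r},\qquad m_\pm=\frac{\pm\dot M/2-r}M,\qquad M(\theta,z)=\prod_{j=1}^g(\mu_j(\theta)-z),
\end{equation}
with $\mu_j\in[E_{2j-1},E_{2j}]$. The map $\theta\mapsto(M,\dot M)$ is a smooth embedding of $\R^g/\Z^g$. The coefficients of $M(\theta+kx,\cdot)$ are differential polynomials in $q_\theta(x)$.

\subsection{Uniform estimates}

Put $I_n=(n,n+1)$. We measure weak closeness on an interval $I$ by
\[
\wn f_I=\sup\Bigl\{\Bigl|\int_Jf\Bigr|:J\subset I\text{ an interval}\Bigr\}.
\]
For $B\ge\max|Q|$, let $\cU_B$ be the set of potentials on $\R$ with $\|u\|_{L^2(I_n)}\le B$ for all $n\in\Z$. We write $u_1|_nu_2$ for the potential equal to $u_1$ on $(-\infty,n)$ and to $u_2$ on $(n,\infty)$. For $n\in\Z$ this operation preserves $\cU_B$. Unless stated otherwise, constants depend only on $\E$ and $B$.

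\begin{lemma}\label{l:neg}
There is $\kappa_B\ge2$ such that for $u,\tilde u\in\cU_B$ and $\kappa\ge\kappa_B$ we have $L_u\ge-\kappa_B^2$, $|m_\pm(x,-\kappa^2)+\kappa|\le1$, and
\[
|m_+(n,-\kappa^2)-\tilde m_+(n,-\kappa^2)|\le\sum_{l\ge n}e^{-(l-n)}\wn{u-\tilde u}_{I_l},\qquad n\in\Z .
\]
The reflected estimate holds for $m_-$.
\end{lemma}

\begin{proof}
For large $\kappa$, the map $p\mapsto-\int_x^\infty e^{-2\kappa(t-x)}(u-p^2)\dd t$ is a contraction of the unit ball of $L^\infty$. If $p$ is its fixed point, then $\exp\int(p-\kappa)$ is a positive solution that decays at $+\infty$. This gives the first two claims. Subtracting the Riccati equations, we find
\[
(m_+-\tilde m_+)(n)=-\int_n^\infty(u-\tilde u)(t)\exp\Bigl(\int_n^t(m_++\tilde m_+)\Bigr)\dd t .
\]
The exponential is decreasing and at most $e^{-(t-n)}$. Apply the second mean value theorem on each $I_l$.
\end{proof}

Let $\cN(B,\delta)$ be the set of $u\in\cU_B$ such that for every $x\in\R$ there is $q\in\cT(\E)$ with
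\[
\wn{u-q}_{(x-1/\delta,\,x+1/\delta)}\le\delta .
\]
This set is weakly compact in $L^2_\loc$ and invariant under integer translations. Write $\by_j=(y_j,y_j')^\intercal$ and $\bw_j=(w_j,w_j')^\intercal$.

\begin{lemma}\label{l:gap}
There are $\delta_B,\eta,C>0$ such that the following hold for $u\in\cN(B,\delta_B)$.
\begin{itemize}
\item[(i)] $\dist(c_j,\sigma(L_u))\ge1/C$ for all $j$.
\item[(ii)] If $|\by_j(x_0)|=1$, then $|\by_j(x_0-t)|+|\bw_j(x_0+t)|\le Ce^{-\eta t}$ for $t\ge0$.
\item[(iii)] If $u_i\to u$ weakly within $\cN(B,\delta_B)$, then $\by_j$, $\bw_j$, and $K$, suitably normalized, converge locally uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
For $q\in\cT(\E)$ we have $\|f\|_{H^1}\le C\|(L_q-c_j)f\|_{H^{-1}}$. Take a partition of unity $\phi_n(x)=\phi(\delta x-n)$ with $\phi\in C_c^\infty(-1,1)$, and let $q$ approximate $u$ on the support of $\phi_n$. Integration by parts gives $\|(u-q)\phi_nf\|_{H^{-1}}\le C\delta\|\phi_nf\|_{H^1}$. The commutator of $\partial_x^2$ with $\phi_n$ has coefficients of size $O(\delta)$. Applying the estimate for $q$ to $\phi_nf$ and summing the squares over $n$, we get
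\[
\|f\|_{H^1}\le C\|(L_u-c_j)f\|_{H^{-1}}+C\delta\|f\|_{H^1}.
\]
For small $\delta$ this proves (i).

The same estimate holds after conjugation by $e^{\pm\eta x}$ for small $\eta$. Hence the Green's kernel satisfies $|y_j(x)w_j(x')|\le Ce^{-\eta(x'-x)}$ for $x\le x'$. For potentials in $\cU_B$, the Cauchy data of a solution are controlled by its supremum over an adjacent unit interval. Thus $|\by_j(x)||\bw_j(x')|\le Ce^{-\eta(x'-x)}$. Since $|\by_j(x_0)||\bw_j(x_0)|\ge\alpha_j$, (ii) follows.

For (iii), normalize at $0$ and pass to a subsequence along which the Cauchy data converge. The solutions then converge locally in $C^1$. By (ii) their limits are the Weyl solutions of $u$, and $K$ converges by dominated convergence.
\end{proof}

\subsection{The perturbation determinant}\label{s:det}

Let $u=q+v$ with $q\in\cT(\E)$ and $v\in L^2$ compactly supported. Choose $y=y^q$ to the left of the support and $w=w^q$ to its right, where the superscript refers to $q$. Put
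\[
D(z)=[y,w]/[y^q,w^q].
\]
The following properties are standard; see \cite{MT}. The function $D$ is analytic on $\C\setminus\E$ and continues meromorphically to the finite part of the Riemann surface of $r$. It tends to $1$ as $z\to\infty$ in the cut plane. Its zeros in $\C\setminus\E$ are simple and are the eigenvalues of $L_u$, and
\begin{equation}\label{eq:krein}
\tr\bigl((L_u-z)^{-1}-(L_q-z)^{-1}\bigr)=-\partial_z\log D(z).
\end{equation}
In particular, $\Im\log D$ is bounded in $\C_+$. To the right of the support, $y-Dy^q$ is a multiple of $w^q$. Finally, $\ell_q=0$ and the Wronskian formula for $\ell_u$ give $\log|D|=\ell_u$ on $\E$.

\section{The Magic Formula}\label{s:magic}

The data of the Weyl solutions at the poles of $\Delta$ form a finite-dimensional system driven by $u$. We use it to prove the Magic Formula and its sum rule, and then to attach a phase to any potential near the torus.

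\subsection{The monodromy matrix}

Assume that no $c_j$ lies in $\sigma(L_u)$, and set
\[
b_j=y_jw_j,\qquad\beta_j=\tfrac12b_j',\qquad\gamma_j=-y_j'w_j',\qquad s=\textstyle\sum_jb_j .
\]
These do not depend on the normalization of $y_j$. The vector $X=(b_j,\beta_j,\gamma_j)_{j=0}^g\in\R^{3g+3}$ solves
\begin{equation}\label{eq:ODE}
b_j'=2\beta_j,\qquad\beta_j'=(u-c_j)b_j-\gamma_j,\qquad\gamma_j'=-2(u-c_j)\beta_j,
\end{equation}
which we abbreviate as $X'=(A_0+uA_1)X$. Summing over $j$ gives, wherever $s\ne0$,
\begin{equation}\label{eq:u}
u=U(X)+\frac{s''}{2s},\qquad U(X):=\frac1s\sum_j(c_jb_j+\gamma_j).
\end{equation}
Introduce the rational functions
\[
b=\sum_j\frac{b_j}{z-c_j},\qquad\beta=\sum_j\frac{\beta_j}{z-c_j},\qquad\gamma=-s+\sum_j\frac{\gamma_j}{z-c_j}
\]
and the monodromy matrix
\begin{equation}\label{eq:T}
T(z)=\begin{bmatrix}\Delta/2-\beta&b\\ \gamma&\Delta/2+\beta\end{bmatrix}
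=\begin{bmatrix}1&0\\-s&1\end{bmatrix}+\sum_j\frac{\bw_j\begin{bmatrix}-y_j'&y_j\end{bmatrix}}{z-c_j}.
\end{equation}
The two expressions agree because $y_j'w_j=\beta_j+\alpha_j/2$ and $y_jw_j'=\beta_j-\alpha_j/2$. The trace of $T$ is $\Delta$ for every potential. Its determinant is governed by the vector $e$ of \eqref{eq:rho}:

\begin{lemma}\label{l:alg}
With $\tau_j=[e_j,w_j]$ we have
\begin{equation}\label{eq:e}
e_j''=(u-c_j)e_j+2s'y_j,\qquad\tau_j'=2s'b_j,\qquad\det T=1+\sum_j\frac{\tau_j}{z-c_j}.
\end{equation}
\end{lemma}

\begin{proof}
Let $c=\operatorname{diag}(c_j)$. Since $(c_l-c_j)K_{jl}=[y_j,y_l]$, we have $Kcw=cKw+sy'-(y'\cdot w)y$. Now $e'=Kw'+sy-y'$, so
\[
e''=K(u-c)w+(y\cdot w')y+s'y+sy'-(u-c)y=(u-c)e+2s'y .
\]
The formula for $\tau_j'$ follows.

By \eqref{eq:T}, $\det T\to1$ at infinity. The residues of $T$ have rank one, so the poles of $\det T$ are simple. Let $T_j$ be the value at $c_j$ of \eqref{eq:T} with the $j$th term omitted. The residue of $\det T$ at $c_j$ is the determinant with columns $T_j\by_j$ and $\bw_j$. The formula for $K_{jl}$ gives
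\[
T_j\by_j=\begin{bmatrix}y_j\\y_j'-sy_j\end{bmatrix}-\sum_{l\ne j}K_{jl}\bw_l=K_{jj}\bw_j-\begin{bmatrix}e_j\\e_j'\end{bmatrix},
\]
so this determinant is $\tau_j$.
\end{proof}

Let $P(z)=\prod_j(c_j-z)$. By Appendix \ref{app:A}, $\Psi^{-1}-\Psi=4r/P$.

\begin{proposition}\label{p:magic}
For $q\in\cT(\E)$ we have $Pb=-2M$, $P\beta=-\dot M$, $s=2$, and $e=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:torus}, $(\Psi-\Psi^{-1})G=-2M/P$ is rational and vanishes at infinity. Since $\Psi-\Psi^{-1}=2\Psi-\Delta$, its residue at $c_j$ is $\alpha_jG(c_j)=b_j$. It therefore equals $b$, and the first three claims follow.

Let $f=y(\cdot,z)$. Using $\int_{-\infty}^xy_jf=[y_j,f]/(z-c_j)$ and then \eqref{eq:Gprime}, we obtain
\[
f-w\cdot\int_{-\infty}^xyf=\Bigl(\frac\Delta2-\beta\Bigr)f+bf'
=\frac\Delta2f+(\Psi-\Psi^{-1})\Bigl(Gf'-\frac{G'}2f\Bigr)=\Psi(z)f .
\]
Letting $z\to c_j$ gives $y_j-(Kw)_j=0$.
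\end{proof}

\subsection{The sum rule}

\begin{proposition}\label{p:sumrule}
For $u=q+v$ as in Theorem \ref{t:magic}, $\int_\R\rho\dd x$ equals the right side of \eqref{eq:sumrule}.
\end{proposition}

\begin{proof}
Expanding the square gives
\[
\rho=w\cdot Kw-2s+(\log\det K)' .
\]
By Proposition \ref{p:magic}, this vanishes for $q$. We subtract the expression for $q$ and integrate.

Let $A=\Delta(L)-2$. The kernel of $A$ equals $-s$ on the diagonal, and $\int_{x'<x}A(x,x')^2\dd x'=w\cdot Kw$. The kernels for $u$ and $q$ are bounded, and by the resolvent identity their difference decays exponentially in $|x|+|x'|$. Since $\Delta(L)^2/2=2+2A+A^2/2$, the first two terms of $\rho$ contribute
\[
\tfrac12\tr\bigl(\Delta(L_u)^2-\Delta(L_q)^2\bigr)=\sum_j\Res_{c_j}\bigl(\Delta\Delta'\log D\bigr).
\]
Here we used \eqref{eq:krein} and its derivative.

For the third term, note that $K=K^q$ to the left of the support of $v$. To its right, $y_j=D(c_j)y_j^q$ up to a decaying solution. Divide the $(j,l)$ entries of $K(x)$ and $K^q(x)$ by $|\by_j^q(x)||\by_l^q(x)|$. By Lemma \ref{l:gap} and compactness of the torus, the rescaled $K^q$ is bounded and uniformly positive definite. The entries of the rescaled $K$ are $D(c_j)D(c_l)$ times those of the rescaled $K^q$, up to $o(1)$ as $x\to\infty$. So the third term contributes $2\sum_j\log|D(c_j)|$.

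Now put $W_\Delta=(\Psi^{-1}-\Psi)\Delta'=4r\Delta'/P$. Near $c_j$ we have $W_\Delta=\Delta\Delta'+2/(z-c_j)+O(1)$. Therefore
\[
\int_\R\rho\dd x=\sum_j\Res_{c_j}\bigl(W_\Delta\log|D|\bigr),
\]
and we can apply Lemma \ref{l:jensen}. On $\E$, $W_\Delta(\lambda+i0)=i\Delta'\sqrt{4-\Delta^2}$ and $\log|D|=\ell_u$. On $\R\setminus\E$, $\Phi_\Delta$ is the real part of a primitive of $W_\Delta$, and it vanishes at the band edges. Integration by parts, as in \eqref{eq:parts}, gives the eigenvalue sum.
\end{proof}

\subsection{Recovering the phase}

Let $X(\theta)$ be the value of $X$ at $x=0$ for the potential $q_\theta$. By Proposition \ref{p:magic} and \eqref{eq:ODE}, $\theta\mapsto X(\theta)$ is a smooth embedding. Call its image $\cM$. For any $X\in\R^{3g+3}$, define $T$ by the first expression in \eqref{eq:T}, and consider
\[
\mathcal C(X)=\Bigl(\det T-1,\ \sum_j\beta_j\Bigr).
\]
The first component lies in the space of dimension $2g+2$ of functions $p/P^2$ with $\deg p\le2g+1$.

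\begin{lemma}\label{l:variety}
In a neighborhood of $\cM$ we have $\dist(X,\cM)\le C|\mathcal C(X)|$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:alg} and Proposition \ref{p:magic}, $\mathcal C$ vanishes on $\cM$. That is,
\begin{equation}\label{eq:mumford}
(P\beta)^2+(Pb)(P\gamma)=-4R\qquad\text{on }\cM .
\end{equation}
It suffices to show that $\mathcal C$ is a submersion at the points of $\cM$. Its zero set is then locally a manifold of dimension $g$, which must coincide with $\cM$, and the estimate follows from the implicit function theorem.

The second component of $\mathcal C$ is a nonzero linear form, so we restrict to variations with $\sum\delta\beta_j=0$. The coefficient of $1/z$ in $\beta^2+b\gamma$ is $-s^2$, and its differential is nonzero. We may therefore also take $\delta s=0$, and it remains to show that
\[
2(P\beta)(P\delta\beta)+(P\gamma)(P\delta b)+(Pb)(P\delta\gamma)
\]
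runs through all polynomials of degree at most $2g$. Here $P\delta\beta$ and $P\delta b$ are arbitrary of degree at most $g-1$, and $P\delta\gamma$ is arbitrary of degree at most $g$. The zeros $\mu_j$ of $Pb=-2M$ are simple. At such a zero, $P\beta$ and $P\gamma$ cannot both vanish, since by \eqref{eq:mumford} $R$ would have a double zero. So the first two terms can take any values at the $\mu_j$, and the third term supplies all multiples of $M$.
\end{proof}

Given a potential $u$ and a sequence $\theta_n\in\R^g$, we write
\begin{equation}\label{eq:dn}
q_n(x)=Q(\theta_n+k(x-n)),\qquad d_n=\wn{u-q_n}_{I_n}+|\theta_{n+1}-\theta_n-k| .
\end{equation}

\begin{proposition}\label{p:phase}
There is $\delta\in(0,\delta_B]$ with the following property. For every $u\in\cN(B,\delta)$ one can choose $\theta_n$ such that the $d_n$ are bounded and, for every $\varepsilon>0$,
\[
d_n\le\varepsilon\|u-q_n\|_{L^2(I_n)}+C_\varepsilon\Bigl(\int_{I_n}\rho\dd x\Bigr)^{1/2},\qquad n\in\Z .
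\]
\end{proposition}

\begin{proof}
If $u_i\in\cN(B,\delta_i)$ and $\delta_i\to0$, then every weak limit of translates of the $u_i$ lies in $\cT(\E)$. By Lemma \ref{l:gap}(iii), $\sup_x\dist(X(x),\cM)$ is therefore as small as we wish once $\delta$ is small. We fix $\delta$ so that Lemma \ref{l:variety} applies, the nearest-point projection onto $\cM$ is smooth, and $s$ and $b_0$ are bounded away from zero. The last requirement can be met because $s=2$ and $b_0=\alpha_0G(c_0)>0$ on $\cM$.

Let $\Pi(X)$ be the phase of the nearest point of $\cM$. Let $\theta(x)\in\R^g$ be a continuous lift of $\Pi(X(x))$, and put $\theta_n=\theta(n)$. The numbers
\[
t_n=\sup_{I_n}\Bigl(|s'|+\sum_j|\tau_j|\Bigr)
\]
are bounded, and $\dist(X,\cM)\le Ct_n$ on $I_n$ by Lemmas \ref{l:alg} and \ref{l:variety}.

The smooth functions $U(X)-Q(\Pi(X))$ and $d\Pi(X)(A_0+U(X)A_1)X-k$ vanish on $\cM$. Hence \eqref{eq:ODE} and \eqref{eq:u} give, on $I_n$,
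\[
u-Q\circ\theta=\frac{s''}{2s}+O(t_n),\qquad\theta'-k=a\,s''+O(t_n),\qquad a=\frac{d\Pi(X)A_1X}{2s}.
\]
As $|X'|\le C(1+|u|)$, the functions $a$ and $1/s$ are bounded and have bounded variation on $I_n$, uniformly in $n$. Integrating by parts, we find first that $\theta(x)-\theta_n-k(x-n)=O(t_n)$ on $I_n$, and then that
\begin{equation}\label{eq:tn}
d_n\le Ct_n,\qquad\|s''\|_{L^2(I_n)}\le C\|u-q_n\|_{L^2(I_n)}+Ct_n .
\end{equation}

It remains to estimate $t_n$. Normalize $|\by_j(n)|=1$. By Lemma \ref{l:gap}(ii), $y$ and $w$ are bounded in $H^2(I_n)$ and $K$ is bounded on $I_n$. In particular $\|e\|^2\le C\int_{I_n}\rho$, where $\|\cdot\|$ is the norm of $L^2(I_n)$. Since $b_0=y_0w_0$, the function $1/y_0$ is also bounded in $H^2(I_n)$. For $f\in C_c^\infty(I_n)$, \eqref{eq:e} yields
\[
\Bigl|2\int s'f\Bigr|=\Bigl|\int e_0\bigl((f/y_0)''-(u-c_0)f/y_0\bigr)\Bigr|\le C\|e\|\,\|f\|_{H^2}.
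\]
The embedding of $H^1(I_n)$ into $C(\overline{I_n})$ is compact, so Ehrling's lemma gives
\[
\sup_{I_n}|s'|\le\varepsilon\|s''\|+C_\varepsilon\|s'\|_{H^{-2}(I_n)}\le\varepsilon\|s''\|+C_\varepsilon\|e\| .
\]
Next, for a fixed bump function $f$ of integral one, $\int\tau_jf=-\int e_j((w_jf)'+w_j'f)=O(\|e\|)$. Together with $\tau_j'=2s'b_j$ this shows that $\sup|\tau_j|\le C\|e\|+C\sup|s'|$. Thus $t_n\le C\varepsilon\|s''\|+C_\varepsilon\|e\|$. Inserting \eqref{eq:tn} and taking $\varepsilon$ small completes the proof.
\end{proof}

\section{A step-by-step sum rule}\label{s:step}

We now introduce a spectral functional that sees the $L^2$ norm. We compute it for compactly supported perturbations and then determine how it changes when potentials are cut and pasted.

\subsection{The functional}

Fix $B$ and distinct points $\zeta_1,\dots,\zeta_{2g}<-\kappa_B^2$. Let
\[
W(z)=-\frac{r(z)\,p_\E(z)}{\prod_{j=1}^{2g}(z-\zeta_j)},
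\]
where $p_\E\ne0$ is a real polynomial of degree at most $g$ such that $W$ has integral zero over each of the $g$ gaps. These are $g$ linear conditions, so $p_\E$ exists. It must change sign in every gap, so it has degree $g$ and exactly one zero in each gap. We give it leading term $(-z)^g$. Then $W(-\kappa^2)\sim-\kappa$, and on $\E$
\[
W(\lambda+i0)=i|W(\lambda)|,\qquad|W(\lambda)|\asymp\dist(\lambda,\R\setminus\E)^{1/2}.
\]
On $[-\kappa_B^2,\infty)\setminus\E$, let $\Phi$ be the primitive of $W$ that vanishes at all band edges. It satisfies $\Phi\asymp\dist(\cdot,\E)^{3/2}$. For $u\in\cU_B$ with $\sigma_\ess(L_u)\subset\E$, define
\[
Z(u)=\frac1\pi\int_\E\ell_u|W|\dd\lambda+\sum_l\Phi(\lambda_l)\in[0,\infty].
\]
Note that $Z=0$ on $\cT(\E)$.

\begin{proposition}\label{p:trace}
Let $u=q+v\in\cU_B$ with $q\in\cT(\E)$ and $v$ compactly supported. Then $Z(u)\le C\|v\|_{L^2}^2$. If $v$ is supported in $I_n$, then
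\[
Z(u)=\tfrac18\|v\|_{L^2}^2+O\bigl(\wn v_{I_n}^2\bigr).
\]
\end{proposition}

\begin{proof}
Let $z=-\kappa^2$ with $\kappa\ge\kappa_B$, let $G$ belong to $q$, and put $\varphi=m_-^q-m_-=(\log(y/y^q))'$. By Section \ref{s:det}, $\log D=\int\varphi$. The Riccati equation gives $\varphi'=v+2m_-^q\varphi-\varphi^2$. Combined with \eqref{eq:Gprime}, this becomes $(G\varphi)'=Gv-\varphi-G\varphi^2$. Hence
\[
\log D=\int Gv\dd x-\int G\varphi^2\dd x .
\]
By \eqref{eq:torus}, the first term is $p/r$ with $p$ a polynomial of degree at most $g$. Moreover,
\begin{equation}\label{eq:phi}
\varphi(x)=\int_{-\infty}^xv(t)\exp\Bigl(\int_t^x(m_-+m_-^q)\Bigr)\dd t,\qquad|m_-+m_-^q+2\kappa|\le2 .
\end{equation}
So $2\kappa\varphi\to v$ in $L^2$ as $\kappa\to\infty$, while $2\kappa G\to1$ uniformly. It follows that $\kappa^3\int G\varphi^2\to\|v\|^2/8$. Lemma \ref{l:jensen2}, \eqref{eq:parts}, and monotone convergence now give
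\[
Z(u)=\tfrac18\|v\|_{L^2}^2-\sum_j\Res_{\zeta_j}W\int G(x,\zeta_j)\varphi(x,\zeta_j)^2\dd x .
\]
By \eqref{eq:phi} and Young's inequality, $\|\varphi\|_{L^2}\le\|v\|_{L^2}$. If $v$ is supported in $I_n$, the second mean value theorem gives $\|\varphi\|_{L^2}\le C\wn v_{I_n}$.
\end{proof}

The same proof applies to the constant background $E_*:=E_{2g}$ with the weight $W_0=-(E_*-z)^{1/2}$, which has no poles. It gives the Zakharov--Faddeev formula \cite{ZF}: for $u=E_*+v$ with $v\in L^2$ compactly supported,
\begin{equation}\label{eq:ZF}
\tfrac18\|v\|_{L^2}^2=\frac1\pi\int_{E_*}^\infty\ell_u|W_0|\dd\lambda+\int_{-\infty}^{E_*}\mathsf n_u|W_0|\dd\lambda .
\end{equation}
Here $\mathsf n_u(\lambda)$ is the number of eigenvalues of $L_u$ below $\lambda$.

\subsection{Cutting and pasting}

Let $L_{u_1}$ and $L_{u_2}$ be bounded below, fix $n\in\Z$, and put $u_{ab}=u_a|_nu_b$ for $a,b\in\{1,2\}$. All four operators are bounded below. Let $m_\pm^a$ be the Weyl functions of $u_a$ at $n$, and let $F_{ab}=m_-^a+m_+^b$. Consider the cross ratio
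\begin{equation}\label{eq:chi}
\chi=\frac{F_{11}F_{22}}{F_{12}F_{21}}=1-\frac{(m_-^1-m_-^2)(m_+^1-m_+^2)}{F_{12}F_{21}} .
\end{equation}
Each $F_{ab}$ is Herglotz, so $\xi=\pi^{-1}\arg\chi$ satisfies $|\xi|\le2$, and $\xi$ vanishes near $-\infty$. By \eqref{eq:atk}, $\log\chi(-\kappa^2)=o(\kappa^{-3})$. By \eqref{eq:ell}, with $\ell_{ab}=\ell_{u_{ab}}$,
\[
\ell_{11}+\ell_{22}=\ell_{12}+\ell_{21}+\log|\chi|\qquad\text{a.e.}
\]
Suppose that the $\zeta_j$ lie below all four spectra. Then Lemma \ref{l:jensen2} and monotone convergence give
\begin{equation}\label{eq:cut}
\frac1\pi\int_\E(\ell_{11}+\ell_{22})|W|+\int_{\R\setminus\E}W\xi
=\frac1\pi\int_\E(\ell_{12}+\ell_{21})|W|+\sum_j\Res_{\zeta_j}W\cdot\log\chi(\zeta_j),
\end{equation}
where both sides may be $+\infty$. The same holds with $[E_*,\infty)$ and $W_0$ in place of $\E$ and $W$, and then there are no residues.

The function $\chi$ is also the cross ratio of the four Wronskians $[y^a,w^b]$. So, off the essential spectra, the eigenvalues of $u_{11}$ and $u_{22}$ contribute simple zeros to $\chi$, and those of $u_{12}$ and $u_{21}$ contribute simple poles.

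\begin{lemma}\label{l:cut}
If $u_1,u_2\in\cU_B$ have essential spectrum in $\E$, then
\[
Z(u_{11})+Z(u_{22})=Z(u_{12})+Z(u_{21})+O\Bigl(\max_j|m_-^1-m_-^2||m_+^1-m_+^2|(\zeta_j)\Bigr).
\]
In particular, the error term is bounded by a constant.
\end{lemma}

\begin{proof}
Apply \eqref{eq:parts} on compact subintervals exhausting $(-\kappa_B^2,\infty)\setminus\E$, and insert the result in \eqref{eq:cut}. The boundary terms tend to zero because $\xi$ is bounded. The values $\log\chi(\zeta_j)$ are estimated by \eqref{eq:chi} and Lemma \ref{l:neg}.
\end{proof}

\begin{proposition}\label{p:step}
Let $u\in\cU_B$ with $\sigma_\ess(L_u)\subset\E$. Let $q_n$ and $d_n$ be as in \eqref{eq:dn}, with $d_n$ bounded, and put $\hat d_n=\sum_{l\ge n}e^{-(l-n)}d_l$. Then
\[
Z(q_n|_nu)=Z(q_{n+1}|_{n+1}u)+\tfrac18\|u-q_n\|_{L^2(I_n)}^2+O(\hat d_n^{\,2}).
\]
\end{proposition}

\begin{proof}
We have $\sup_\R|q_{l+1}-q_l|\le Cd_l$, and hence $\wn{u-q_n}_{I_l}\le C(d_n+\dots+d_l)$ for $l\ge n$. By Lemma \ref{l:neg}, the Weyl functions at $x=n+1$ and $z=\zeta_j$ of all potentials below differ from those of $q_n$ by $O(\hat d_n)$. We apply Lemma \ref{l:cut} three times, always cutting at $n+1$. The pairs $(q_n|_nu,\ q_n)$, $(q_n|_{n+1}u,\ q_{n+1})$, and $(q_n,\ q_{n+1})$ give
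\begin{align*}
Z(q_n|_nu)&=Z\bigl(q_n+1_{I_n}(u-q_n)\bigr)+Z(q_n|_{n+1}u)+O(\hat d_n^{\,2}),\\
Z(q_n|_{n+1}u)&=Z(q_n|_{n+1}q_{n+1})+Z(q_{n+1}|_{n+1}u)+O(\hat d_n^{\,2}),\\
0&=Z(q_n|_{n+1}q_{n+1})+Z(q_{n+1}|_{n+1}q_n)+O(\hat d_n^{\,2}).
\end{align*}
Since $Z\ge0$, the last line shows that $Z(q_n|_{n+1}q_{n+1})=O(\hat d_n^{\,2})$. Now use Proposition \ref{p:trace} in the first line.
\end{proof}

\subsection{A uniform bound on the potential}

The functional $Z$ was defined only on $\cU_B$. The next lemma shows that this is no restriction.

\begin{lemma}\label{l:unif}
Suppose that $L_u$ is bounded below, $\sigma_\ess(L_u)\subset\E$, and $\int_{E_*}^\infty\ell_u|W_0|<\infty$. Then $u\in\cU_B$ for some $B$.
\end{lemma}

\begin{proof}
Fix $\lambda_*<\min(0,\inf\sigma(L_u))$. For a semibounded potential $f$ with essential spectrum in $[0,\infty)$, put
\[
Z_0(f)=\frac1\pi\int_{E_*}^\infty\ell_f|W_0|+\int_{-\infty}^{\lambda_*}\mathsf n_f|W_0| .
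\]
Then $Z_0(u)<\infty$, and $Z_0$ vanishes for the constant potential $E_*$. In \eqref{eq:cut} for $W_0$, we have $W_0\xi=|W_0|(\mathsf n_{11}+\mathsf n_{22}-\mathsf n_{12}-\mathsf n_{21})$ on $(-\infty,\lambda_*)$, and $|\xi|\le2$ on $(\lambda_*,E_*)$. Therefore
\[
Z_0(u_{12})+Z_0(u_{21})\le Z_0(u_{11})+Z_0(u_{22})+C_0,\qquad C_0=2\int_{\lambda_*}^{E_*}|W_0| .
\]
Let $v_n=1_{I_n}(u-E_*)$. Cutting twice against the constant potential gives $Z_0(E_*+v_n)\le Z_0(u)+2C_0$. By Bargmann's bound, $L_{E_*+v_n}$ has at most $1+\|v_n\|_{L^2}$ eigenvalues below $E_*$. So \eqref{eq:ZF} yields
\[
\tfrac18\|v_n\|_{L^2}^2\le Z_0(u)+2C_0+C_0\bigl(1+\|v_n\|_{L^2}\bigr),
\]
which bounds $\|v_n\|_{L^2}$ uniformly in $n$.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:magic}]
Combine \eqref{eq:rho} with Propositions \ref{p:magic} and \ref{p:sumrule}. Writing $|\Psi|=e^{-t}$ on $\R\setminus\E$, we have $\Phi_\Delta=\sinh2t-2t\ge0$.
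\end{proof}

Two preparations remain for Theorem \ref{t:KS}. The first moves condition (c) to the whole line.

\begin{lemma}\label{l:ext}
Extend $u$ to $\R$ by some $q\in\cT(\E)$ on $(-\infty,0)$. Then \textup{(c)} holds if and only if $\sigma_\ess(L_u)\subset\E$ and
\begin{equation}\label{eq:whole}
\int_\E\ell_u\dist(\lambda,\R\setminus\E)^{1/2}\dd\lambda+\sum_{\lambda\in\sigma(L_u)\setminus\E}\dist(\lambda,\E)^{3/2}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
A Dirichlet condition at $0$ changes the resolvent by rank one. The left half-line operator has essential spectrum $\E$ and at most $g$ eigenvalues outside $\E$. So the conditions on the essential spectrum agree, and by interlacing so do those on the eigenvalues.

For $\mathsf a,\mathsf b\in\C_+$ at hyperbolic distance $d$, let
\[
S(\mathsf a,\mathsf b)=\log\frac{|\mathsf a-\bar{\mathsf b}|^2}{4\Im\mathsf a\Im\mathsf b}=2\log\cosh(d/2).
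\]
Convexity of $\log\cosh$ and the inequality $\cosh2t\le\cosh^4t$ give $S(\mathsf a,\mathsf b)\le2S(\mathsf a,\mathsf c)+2S(\mathsf c,\mathsf b)$. The logarithm in \eqref{eq:QS} is $S(m,i\sqrt\lambda)$, while $2\ell_u=S(m,m_+^q)$ because $q$ is reflectionless. By \eqref{eq:torus}, $S(m_+^q,i\sqrt\lambda)$ is $O(\lambda^{-2})$ at infinity and has at most logarithmic singularities. It is thus integrable against the weight, and the two integrals converge together.
\end{proof}

The second is Remling's theorem \cite{Rem}. \emph{If $u$ is uniformly locally integrable on $[0,\infty)$, then every weak limit of translates $u(\cdot+x_i)$ with $x_i\to\infty$ is reflectionless on $\{\lambda:\Im m(\lambda+i0)>0\}$.} We also use that the spectrum of such a limit is contained in $\sigma_\ess(H_u)$; see \cite{Rem,LS}.

\begin{proof}[Proof of Theorem \ref{t:KS}]
We show that each of the three conditions is equivalent to the existence of $\theta_n\in\R^g$ with
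\begin{equation}\label{eq:star}
\sum_{n\ge0}\Bigl(\|u-q_n\|_{L^2(I_n)}^2+|\theta_{n+1}-\theta_n-k|^2\Bigr)<\infty .
\end{equation}

\emph{\eqref{eq:star} $\Rightarrow$ (b) $\Rightarrow$ (a) $\Rightarrow$ \eqref{eq:star}.} For the first implication, interpolate the $\theta_n$ linearly. For the second, compare $u$ on $(n,n+2)$ with $Q(\theta(n)+k(x-n))$. For the third, the facts stated after \eqref{eq:torus} show that $\theta\mapsto q_\theta|_{(0,1)}\in L^2(0,1)$ is an injective immersion of a compact manifold. It is therefore bi-Lipschitz. Consecutive minimizers in (a) are square-summably close on their common interval. Hence so are their phases, and suitable lifts to $\R^g$ satisfy \eqref{eq:star}.

\emph{\eqref{eq:star} $\Rightarrow$ (c).} Extend $u$ by $q=q_0$ to the left. Then $u\in\cU_B$ for some $B$. Let $u_N=u|_Nq_N$. Apply Proposition \ref{p:step} to $u_N$, with $\theta_l$ replaced by $\theta_N+k(l-N)$ for $l>N$, and sum over $0\le n<N$. Since $Z(q_N)=0$ and $\sum\hat d_n^{\,2}\le C\sum d_n^2$, we get $\sup_NZ(u_N)<\infty$.

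The operators $L_{u_N}$ converge to $L_u$ in the strong resolvent sense. So every point of $\sigma(L_u)\setminus\E$ is a limit of eigenvalues of the $L_{u_N}$. The sum of $\Phi$ over any finite subset of $\sigma(L_u)\setminus\E$ is then at most $\sup_NZ(u_N)$. Thus $\sigma_\ess(L_u)\subset\E$, and the sum in \eqref{eq:whole} converges.

For the integral, let $m_N$ be the Weyl function of $H_{u_N}$. On $\E$,
\[
\ell_{u_N}=-\tfrac12\log(1-|\varrho_N|^2),\qquad\varrho_N=1-\frac{m_+^q+m_-^q}{m_N+m_-^q}.
\]
Let $J$ be a compact interval in the interior of $\E$. On a one-sided neighborhood of $J$ in $\C_+$, $\Im m_-^q$ is bounded below. There the $\varrho_N$ are uniformly bounded, and they converge pointwise since $m_N\to m$. Their boundary values therefore converge weakly in $L^2(J)$. The function $-\log(1-|\varrho|^2)$ is convex, so $\int_J\ell_u|W|\le\liminf\int_J\ell_{u_N}|W|$. This proves \eqref{eq:whole}, and Lemma \ref{l:ext} gives (c).

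\emph{(c) $\Rightarrow$ \eqref{eq:star}.} Extend $u$ to the left by any element of $\cT(\E)$. By Lemmas \ref{l:ext} and \ref{l:unif}, $u\in\cU_B$ for some $B$, and $Z(u)<\infty$. Let $\delta$ be given by Proposition \ref{p:phase}. We proceed in three steps.

\emph{Step 1: the tail is near the torus.} By \eqref{eq:QS}, $\Im m>0$ a.e.\ on $\E$. By Remling's theorem, all weak limits of $u(\cdot+x)$ as $x\to\infty$ lie in $\cT(\E)$. Weak convergence in $L^2_\loc$ implies locally uniform convergence of primitives. So there is an integer $n_0\ge0$ such that for every $x\ge n_0$ some $q^x\in\cT(\E)$ satisfies
\[
\wn{u-q^x}_{(x-2/\delta,\,x+2/\delta)}\le\delta .
\]
Put $q=q^{n_0}$ and $u_*=q|_{n_0}u$. Then $u_*\in\cN(B,\delta)$, and $Z(u_*)<\infty$ by Lemma \ref{l:cut}.

\emph{Step 2: the error in the Magic Formula is finite.} To use Theorem \ref{t:magic}, we steer the potential slowly back to $q$. Fix a large $\Lambda\ge2/\delta$. For an integer $N\ge n_0+2/\delta$, define $f_N$ as follows:
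\begin{itemize}
\item on $(N,N+\Lambda)$, let $f_N=q^N$;
\item on $(N+\Lambda,N+2\Lambda)$, let $f_N=Q\circ\theta$, where $\theta$ is affine, joins the phase of $q^N$ to that of $q$, and satisfies $|\theta'-k|\le\sqrt g/\Lambda$;
\item elsewhere, let $f_N=q$.
\end{itemize}
If $\Lambda$ is large enough in terms of $\delta$, then $u_N:=u_*|_Nf_N$ belongs to $\cN(B,\delta)$ for all $N$. It is a compactly supported perturbation of $q$. By Lemma \ref{l:cut} and Proposition \ref{p:trace},
\[
Z(u_N)\le Z(u_*)+Z(f_N)+C\le Z(u_*)+C\Lambda+C .
\]
On $\E$ we have $\Delta'\sqrt{4-\Delta^2}\le C|W|$. By Lemmas \ref{l:neg} and \ref{l:gap}(i), the eigenvalues of $L_{u_N}$ stay in a bounded set and away from the $c_j$, and there $\Phi_\Delta\le C\Phi$. Theorem \ref{t:magic} therefore shows that $\int\rho[u_N]\le CZ(u_N)$, which is bounded in $N$. By Lemma \ref{l:gap}(iii) and Fatou's lemma,
\[
\int_\R\rho[u_*]\dd x<\infty .
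\]

\emph{Step 3: conclusion.} Let $\theta_n$ be given by Proposition \ref{p:phase} for $u_*$, and put
\[
\Sigma_N=\sum_{n_0\le n<N}\|u-q_n\|_{L^2(I_n)}^2 .
\]
By Step 2, $\sum_{n_0\le n<N}d_n^2\le2\varepsilon^2\Sigma_N+C_\varepsilon$, with $C_\varepsilon$ depending on $u$ but not on $N$. By Lemma \ref{l:cut}, $Z(q_{n_0}|_{n_0}u)$ is finite. Sum Proposition \ref{p:step} over $n_0\le n<N$, and use $Z\ge0$ and the boundedness of the $d_n$. This gives
\[
\tfrac18\Sigma_N\le Z(q_{n_0}|_{n_0}u)+C+C\sum_{n_0\le n<N}d_n^2\le C\varepsilon^2\Sigma_N+C_\varepsilon' .
\]
For small $\varepsilon$ it follows that $\Sigma_N$ is bounded, and then $\sum d_n^2<\infty$. This is \eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:measure}]
By the Herglotz representation and \eqref{eq:atk}, $m-m_+^q$ is the Cauchy transform of a compactly supported finite measure. Hence $m(\lambda+i0)=i\sqrt\lambda+O(\lambda^{-1/2})$, and \eqref{eq:QS} converges at infinity. The function $m(z)-\sqrt{-z}$ is Herglotz, so $\log|m+i\sqrt\lambda|$ is locally integrable. On bounded parts of $\E$, \eqref{eq:QS} is thus equivalent to the stated condition on $\log\nu'$. Now apply Theorem \ref{t:KS}.
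\end{proof}

\appendix

\section{The Ahlfors function of a finite-gap set}\label{app:A}

The zeros and poles of $h$ interlace, so $h$ is a Herglotz function, and $h^{-1}([0,\infty])=\E\cup\{\infty\}$. Hence $\Re\sqrt{-h}>0$ on $\C\setminus\E$. So $\Psi$ is analytic and single-valued there, with $|\Psi|<1$ and unimodular boundary values. That $\Psi$ solves the Ahlfors problem is a theorem of Pommerenke \cite{Pom}; we do not need this extremal property.

On $(-\infty,0)$ and on each gap, $h$ increases from $-\infty$ to $0$. It therefore takes the value $-1$ at exactly one point $c_j$ in each of these intervals, and these are the zeros of $\Psi$. A direct computation gives
\[
\Delta=2-\frac4{h+1},\qquad\Delta^2-4=-\frac{16h}{(h+1)^2}=-\frac{16R}{P^2}.
\]
The first identity is \eqref{eq:Delta}, with $\alpha_j=4/h'(c_j)$. The second gives $\Psi^{-1}-\Psi=4r/P$, the sign being fixed near $-\infty$. Finally, $\Im\Delta>0$ and $|\Psi|<1$ on $\C_+$, so $\Im\Psi<0$ there. Thus $\Psi^{-1}-\Psi=i\sqrt{4-\Delta^2}$ on the upper side of $\E$.

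\section{A Jensen formula}\label{app:B}

In this appendix $\E$ may also be a half-line $[E_*,\infty)$, with $g=0$ and $r=(E_*-z)^{1/2}$. Let $f$ be analytic and zero-free in $\C_+$, with $\Im\log f$ bounded, and put $\xi(\lambda)=\pi^{-1}\Im\log f(\lambda+i0)$. Let $V$ be $r$ times a real rational function whose poles lie in $\R\setminus\E$. Assume that near each of these poles $f$ continues analytically and is real and nonzero on the axis. There $\xi$ is constant, and $\log|f|$ stands for the analytic function $\log f-i\pi\xi$.

\begin{lemma}\label{l:jensen}
If $V=O(|z|^{-3/2})$ at infinity, then
\[
\frac1\pi\int_\E\Im V(\lambda+i0)\log|f|\dd\lambda+\Re\int_{\R\setminus\E}V\xi\dd\lambda=\sum\Res\bigl(V\log|f|\bigr),
\]
where the second integral passes above each pole on a small semicircle.
\end{lemma}

\begin{proof}
Transferred to the disk, $\log f$ lies in every $H^p$ with $p<\infty$, by M.~Riesz's theorem. H\"older's inequality then gives $(z+i)^{-3/2}\log f\in H^1(\C_+)$. So the integral of $V\log f$ over the indented real line vanishes. Take imaginary parts. The function $V$ is imaginary on $\E$ and real elsewhere on $\R$. Near a pole, $V\log|f|$ is real on the axis, so its integral over the semicircle has imaginary part $-\pi\Res(V\log|f|)$.
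\end{proof}

Suppose that $f$ is real and meromorphic on a neighborhood of $[\lambda',\lambda'']\subset\R\setminus\E$, with no zero or pole at the endpoints. Then $\xi$ drops by one at each simple zero and rises by one at each simple pole. If $\Phi$ is the real part of a primitive of $V$, integration by parts gives
\begin{equation}\label{eq:parts}
\Re\int_{\lambda'}^{\lambda''}V\xi\dd\lambda=\bigl[\Phi\xi\bigr]_{\lambda'}^{\lambda''}+\sum_{f(\lambda)=0}\Phi(\lambda)-\sum_{f(\lambda)=\infty}\Phi(\lambda).
\end{equation}

For growing weights we insert the factor $\omega_\kappa(z)=2\kappa^4/((z+\kappa^2)(z+2\kappa^2))$, which increases to $1$ on $[0,\infty)$ as $\kappa\to\infty$.

\begin{lemma}\label{l:jensen2}
Suppose that $V(-\kappa^2)\sim-\kappa$, that the poles $\zeta_j$ of $V$ are simple, and that $\log f$ is real on an open left half-line containing them. Suppose also that $\log f=p/r+f_1$ there, where $p$ is a real polynomial of degree at most $g$ and $\kappa^3f_1(-\kappa^2)\to-\mathsf A$. Then
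\[
\lim_{\kappa\to\infty}\frac1\pi\int_\E\omega_\kappa\Im V(\lambda+i0)\log|f|\dd\lambda+\int_{\R\setminus\E}V\xi\dd\lambda=\mathsf A+\sum_j\Res_{\zeta_j}V\cdot f_1(\zeta_j).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:jensen} to $\omega_\kappa V$. The function $\omega_\kappa Vp/r$ is rational and $O(z^{-2})$, so its residues sum to zero. The residues of $\omega_\kappa Vf_1$ at $-\kappa^2$ and $-2\kappa^2$ tend to $2\mathsf A$ and $-\mathsf A$, respectively. The remaining terms converge because $\omega_\kappa\to1$ uniformly on bounded sets and $\xi$ vanishes near $-\infty$.
\end{proof}

\end{document}
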